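\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\eps{\varepsilon}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\lra{\leftrightarrow}
\def\nlra{\nleftrightarrow}
\def\es{\emptyset}
\newcommand{\la}[1]{\langle #1\rangle}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[The critical quantum Ising model in three dimensions]{The free field limit of the critical quantum Ising model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the ground state of the transverse field Ising model on $\ZZ^3$ has only Gaussian scaling limits as the field decreases to its critical value. At the critical field it converges to the massless free field on $\RR^4$, along a set of dyadic scales of density one.
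\end{abstract}

\maketitle

\section{Introduction}

This note concerns the ground state of the Hamiltonian
\[
H=-\sum_{x\sim y}\sigma^{(3)}_x\sigma^{(3)}_y-h\sum_x\sigma^{(1)}_x
\]
on $\ZZ^3$. For $z=(x,t)\in\ZZ^3\times\RR$ let $\sigma_z=e^{tH}\sigma_x^{(3)}e^{-tH}$, and let $\la{\sigma_{z_1}\dotsm\sigma_{z_k}}$ be the time-ordered expectation. The model is ordered below a critical field $h_c\in(0,\infty)$ and disordered above it. At $h_c$ it is predicted to scale to a free relativistic field \cite{S}, although no symmetry of the model relates space to time.

We prove two results in this direction. The first is that every spread out average of the spins is asymptotically Gaussian, uniformly as $h$ decreases to $h_c$ and at $h_c$ itself (Theorem \ref{thm:gauss}). The second identifies the limit at $h_c$ (Theorem \ref{thm:free}). Rescale space, time and the spins by suitable factors, each of the form $2^nn^{O(1)}$. Then, along a set of $n$ of density one, all correlations converge to those of the Gaussian field on $\RR^4$ with covariance
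\[
\frac{1}{\pi^2(|x-x'|^2+|t-t'|^2)}.
\]
In particular the limit is invariant under rotations that mix space and imaginary time, which is the Euclidean form of Lorentz invariance.

For the quantum model, sharpness of the transition is due to Bj\"ornberg and Grimmett \cite{BG} and to Crawford and Ioffe \cite{CI}. Bj\"ornberg \cite{B} proved an infrared bound and found the susceptibility up to a logarithm; see also \cite{KS}. We know of no earlier result on the scaling limit in three dimensions, which is the upper critical dimension. For the classical model, Gaussianity is due to Aizenman \cite{A} and Fr\"ohlich \cite{F} above four dimensions, and to Aizenman and Duminil-Copin \cite{AD} in four; see also \cite{P}. The proof in \cite{AD} uses regularity of the two-point function that comes from the full cubic symmetry, and it does not identify the covariance of the limit.

Like \cite{AD}, we show that two random current clusters which meet must meet many times. We do this by Chebyshev's inequality over nearly uncorrelated scales around one point, a technique used for Brownian motion by Benjamini and Kozma \cite{BK}, and we need no mixing estimate. We then show that the volume of a cluster obeys Kac's moment formula. This makes the limiting covariance the Green function of a L\'evy process. A lower bound obtained by the method of Duminil-Copin and Panis \cite{DP} leaves room for jumps at few scales only. Our argument does not settle the following.

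\smallskip
\noindent{\bf Question:} Does the convergence hold along all scales, and does the ratio of the time unit to the space unit converge?

\section{Proofs}

We first collect the facts that we use. Throughout, $h\in[h_c,2h_c]$, and the constants $c,C$ do not depend on $h$. Time is the coordinate $z_0$, and integrals over a space coordinate are sums. Write $G(z)=G_h(z)=\la{\sigma_0\sigma_z}$ and $\chi(h)=\int G_h$.

By the Trotter formula, the correlations are locally uniform limits of those of classical Ising models on finite boxes of $\ZZ^3\times\eps\ZZ$ with free boundary. The coupling is $\eps$ on space edges and $J$ on time edges, where $e^{-2J}=\eps h$. One lets $\eps\to0$ and then lets the box grow. We call these finite models \emph{approximants}, give each vertex volume $\eps$, and write $G(z,z')$ for the two-point function of whichever model is in use. By Griffiths' inequalities, correlations increase with the box and decrease with $h$, and $G_h\uparrow G_{h_c}$ as $h\downarrow h_c$.

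\begin{enumerate}
\item[(F1)] For $h>h_c$, $G$ decays exponentially \cite{BG}. By \cite[Theorems 1.2 and 1.3]{B} (after rescaling time),
\[
0\le\widehat G(p)\le\frac C{|p|^2},\qquad \frac c\tau\le\chi(h_c+\tau)\le\frac{C|\log\tau|}\tau
\]
for $p\in\RR\times[-\pi,\pi]^3$ and small $\tau>0$. The first bound passes to $h_c$. So $\widehat G\in L^1\cap L^{3/2}$, and hence $G\in L^3$ and $G$ vanishes at infinity.
\item[(F2)] $G$ is even and nonincreasing in each $|z_i|$, and $G(x,t)\le G(y,t)$ if $|y|_1\le|x|_\infty$. These are the Messager--Miracle-Sol\'e inequalities; see \cite[\S5]{AD}.
\item[(F3)] Let $h>h_c$. By reflection positivity, the Fourier transform of $G$ in the three coordinates other than $z_i=s$ has the form
\[
\widetilde G_i(s,q)=\int e^{-E|s|}\rho_{i,q}(dE)
\]
with $\rho_{i,q}$ a positive measure on $(0,\infty]$. So $G(se_0)$ is convex in $s\ge0$, and $\widehat G$ is nonincreasing in each $|p_i|$. Both properties pass to $h_c$.
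\item[(F4)] Every correlation is at most its \emph{Wick sum}, the sum over pairings of the products of two-point functions \cite{N2}. If $X$ is a nonnegative combination of spins with variance $1$ and fourth cumulant $-\kappa$, then $-\kappa s^4/24\le\log\EE e^{sX}-s^2/2\le0$ for real $s$ \cite{N1}.
\end{enumerate}

On an approximant, let $\PP^{A,B}$ be the law of two independent random currents with sources $A$ and $B$, and let $Z^{A,B}[\,\cdot\,]=\la{\sigma_A}\la{\sigma_B}\EE^{A,B}[\,\cdot\,]$. An edge is open if either current uses it, and $\cC(S)$ is the union of the open clusters meeting $S$. A repeated source cancels, but still counts as a point in connection events. The switching lemma \cite{A} says that, for a function $F$ of the sum of the currents,
\begin{equation}\label{eq:switch}
Z^{A,B}[F]=Z^{A\triangle B,\es}[F;\text{ each cluster contains an even number of points of }B].
\end{equation}
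Let $r_A(K)\in[0,1]$ be the factor by which $\la{\sigma_A}$ decreases when the vertices of $K$ are deleted, with $r_A(K)=0$ if $K$ meets $A$. Suppose that $S\supset A_1\cup B_1$ and that $F$ depends only on $K=\cC(S)$ and its open edges. Conditioning on these gives
\begin{equation}\label{eq:cond}
Z^{A_1\cup A_2,B_1\cup B_2}[F;\,S\nlra A_2\cup B_2]
=\la{\sigma_{A_2}}\la{\sigma_{B_2}}\,Z^{A_1,B_1}[F\,r_{A_2}(K)r_{B_2}(K)].
\end{equation}
Let $U_4$ be the four-point function minus its Wick sum. The next lemma is known (see \cite{A} and \cite[Appendix A]{AD}), and we include the short proof.

\begin{lem}\label{lem:cur}
\begin{enumerate}
\item[(a)] $Z^{xy,\es}[F;v\in\cC(x)]=Z^{xv,vy}[F]$.
\item[(b)] $\PP^{A,\es}[S\lra A]\le\PP^{A,B}[S\lra A\cup B]\le\PP^{A,\es}[S\lra A]+\PP^{B,\es}[S\lra B]$.
\item[(c)] $Z^{xy,\es}[v,w\in\cC(x)]\le G(x,v)G(v,w)G(w,y)+G(x,w)G(w,v)G(v,y)$.
\item[(d)] $0\le-U_4(x,y,z,w)\le2\,Z^{xy,\es}\otimes Z^{zw,\es}[\cC(x)\cap\cC'(z)\ne\es]$, where $\cC'$ refers to the second pair of currents.
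\item[(e)] Given the parities of the currents, time edges are closed independently, each with probability at most $\cosh^{-2}J\le4\eps h$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is \eqref{eq:switch}. By \eqref{eq:cond},
\[
\PP^{A,B}[S\nlra A\cup B]=\EE^{\es,\es}[r_A(\cC(S))r_B(\cC(S))],
\]
and $r+r'-1\le rr'\le r$ gives (b). Parts (a) and (b) give (c). For (d), \eqref{eq:switch} gives $U_4=-2Z^{xy,zw}[x\lra z]$. Further, $\PP^{xy,zw}[x\nlra z]=\EE^{xy,\es}[r_{zw}(\cC(x))]$, and for every fixed $K$ we have $r_{zw}(K)\ge\EE^{\es,\es}[r_{zw}(\cC(K))]=\PP^{zw,\es}[z\nlra K]$. For (e), note that an even current on a time edge is zero with probability $1/\cosh J$.
\end{proof}

We now prove Gaussianity. For a compactly supported positive measure $f$ on $\ZZ^3\times\RR$, write $\sigma(f)=\int\sigma_z\,f(dz)$.

\begin{thm}\label{thm:gauss}
Let $h_j\in[h_c,2h_c]$ and let $f_j$ be such measures, with $\var\sigma(f_j)=1$ and
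\[
\delta_j\coloneqq\sup_z\la{\sigma(f_j)\sigma_z}\to0 .
\]
Then $\sigma(f_j)$ converges in law to a standard Gaussian. Moreover, for each $k$, the difference between the $k$-point function and its Wick sum tends to $0$ in $L^1(f_j^{\otimes k})$.
\end{thm}

By (F1) and (F2), the theorem applies to the normalised sum of the spins over any sequence of boxes whose diameters tend to infinity. The boxes may have any shape, and may lie at a single time.

\begin{proof}
By (F4) it is enough to show that $\kappa\coloneqq\int|U_4|\,df^{\otimes4}\to0$, where we drop the index $j$. Put $\varphi=G*f$, so that $\varphi\le\delta$.

Work first on an approximant. Define the probability measure
\[
\PP_u=\varphi(u)^{-1}\int Z^{xu,\es}\,f(dx).
\]
Let $I$ be the intersection of the two clusters in Lemma \ref{lem:cur}(d), and let $|I|$ be its volume. We have
\[
\mathbf 1\{I\ne\es\}=\int_0^\infty\!\!\int\mathbf 1\{u\in I\}e^{-\lambda|I|}\,du\,d\lambda .
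\]
By (a), the indicator of $u\in I$ changes the sources to $xu,uy$ and $zu,uw$. Given one cluster, $e^{-\lambda|I|}$ is the probability that the other avoids a random subset of it. So by (b), removing the sources $uy$, and then $uw$, only increases its expectation. Integrating over $\lambda$ and over $x,y,z,w$ gives
\begin{equation}\label{eq:tree}
\kappa\le2\int\varphi(u)^4\,\EE_u\otimes\EE_u\big[|I|^{-1}\big]\,du,
\end{equation}
where $I$ is now the intersection of two independent copies of $\cC(u)$.

The set $I$ contains the time segment through $u$ that ends at the first closed edge in each direction. By (e), $\PP(|I|\le s)\le(8hs)^2$ for $u$ at distance at least $s$ from the ends of the box. Near the ends we use the same bound for a slightly longer box, and restrict the intersection to an interior box: when the outer box grows first, this changes nothing in the limit, as we explain at the end of the proof. Hence
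\begin{equation}\label{eq:neg}
\EE|I|^{-3/2}\le C,
\end{equation}
and $\kappa\le C\|\varphi\|_4^4$ in the limit. We may assume that $h_j$ converges, and we distinguish two cases.

Suppose first that $\lim h_j>h_c$ or that $G_{h_c}\in L^2$. Then the $G_{h_j}$ are eventually bounded by one function in $L^2$. Split that function into a compactly supported part and a part of $L^2$ norm at most $\eta$. With $\Lambda=\|\varphi\|_4^4$, the inequalities of Cauchy--Schwarz and Young give
\[
\Lambda^2=(\varphi^3,G*f)^2\le(\varphi^3,G*\varphi^3)\le\eta\Lambda^{3/2}+C_\eta\delta^2\Lambda .
\]
So $\Lambda\to0$, and we are done.

Suppose now that $h_j\to h_c$ and $G_{h_c}\notin L^2$. Let $\nabla$ consist of the time derivative and the space differences. By (F1) and the four-dimensional Sobolev inequality,
\begin{equation}\label{eq:sob}
\|\varphi\|_4^2\le C\|\nabla\varphi\|_2^2\le C\int|p|^2\widehat G^2|\widehat f|^2\le C\int\widehat G|\widehat f|^2\le C .
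\end{equation}
So we need to show that $|I|$ is large for most $u$.

We construct a weight, using $G=G_{h_c}$. Fix a large integer $m$. Let $B_R=\{|z|_\infty\le R\}$, $b(R)=\int_{B_R}G^2$, and $a_i=\mathbf 1_{B_{R_i}}/b(R_i)$ for integers $R_1<\dots<R_m$ to be chosen. Put
\[
\mathcal E(a,a')=\iint a(v)a'(w)G(v-w)^2\big(G(v)+G(w)\big)^2\,dv\,dw .
\]
We have $\int a_iG^2=1$, and by (F2), $\int a_i(w)G(v-w)^2dw\le1$ for every $v$. Hence $\mathcal E(a_i,a_i)\le4$. Since $(G(v)+G(w))^2\le G(v)^2+3G(w)$, we also have
\[
\mathcal E(a_i,a_l)\le1+3\|a_i\|_1\|G\|_3^3/b(R_l).
\]
As $b(R)\to\infty$, we may choose the radii successively so that $b(R_1)\ge m$ and $\mathcal E(a_i,a_l)\le1+1/m$ for $i<l$. The average $a=\frac1m\sum a_i$ then satisfies
\[
a\le1/m,\qquad\int aG^2=1,\qquad\mathcal E(a,a)\le1+4/m .
\]

Call $u$ good if $|\varphi(u+v)/\varphi(u)-1|\le1/m$ for all $v\in B_{R_m}$. For any other $u$ we have $\varphi(u)^2\le C_m\int_{u+B_{R_m}}|\nabla\varphi|^2$. By \eqref{eq:neg} and \eqref{eq:sob}, these points contribute at most $C_m\delta^2$ to \eqref{eq:tree}.

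For good $u$, let $N=\int a(v)\mathbf 1\{u+v\in I\}\,dv$. By (a) and (c),
\begin{align*}
\PP_u[v\in\cC(u)]&=G(u,v)\varphi(v)/\varphi(u),\\
\PP_u[v,w\in\cC(u)]&\le G(v,w)\big(G(u,v)\varphi(w)+G(u,w)\varphi(v)\big)/\varphi(u).
\end{align*}
Thus, for large $j$ and in the limit of the approximants, $\EE N\ge1-C/m$ and $\EE N^2\le1+C/m$. Since $|I|\ge mN$, Chebyshev's inequality gives $\PP(|I|<m/2)\le C/m$. H\"older's inequality and \eqref{eq:neg} then give $\EE|I|^{-1}\le Cm^{-1/3}$. Altogether $\limsup\kappa\le Cm^{-1/3}$, and $m$ is arbitrary.

It remains to treat the two ends of the box in time. Let $I_0$ be the set of points of $I$ within time distance $1$ of these ends. Apply the argument leading to \eqref{eq:tree} with the integral over $u$ restricted to $I\setminus I_0$ and with $I\setminus I_0$ in place of $I$, cut at time distance $1$ from the ends. The only new feature is a segment through $u$ that is truncated on one side, at distance $s_u$ from $u$. For it $\PP(|I|\le s)\le Cs$ when $s>s_u$, so $\EE|I|^{-1}\le C(1+\log_+(1/s_u))$, which is integrable in time. The same bound holds at the ends themselves. So in fact no cutting is needed: in \eqref{eq:tree} the points $u$ within time distance $1$ of the ends contribute at most
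\[
C\int_{\text{these }u}\varphi(u)^4\big(1+\log_+(1/s_u)\big)\,du,
\]
with $s_u$ the distance to the end. By Griffiths' inequality $\varphi$ changes by a bounded factor over unit time, and $\varphi\in L^4$, so this tends to $0$ as the box grows. For all other $u$, \eqref{eq:neg} holds as stated, and $C\varphi^4$ dominates the integrand.
\end{proof}

To identify the limit we need to know that the infrared bound is almost sharp. We adapt the argument of \cite{DP}. The extra difficulty is that we have no pointwise bound of the right order on $G$ along the time axis.

\begin{lem}\label{lem:lower}
For $L\ge2$ we have $\int_{|z|_\infty\le L}G_{h_c}\ge cL^2/(\log L)^5$.
\end{lem}

\begin{proof}
Let $h>h_c$ and fix a direction $i$. Let $g(s)=\widetilde G_i(s,0)$ and let $m\in(0,C]$ be its rate of exponential decay. By (F3), $g$ is convex and decreasing on $s\ge0$, $g(s+r)\le e^{-mr}g(s)$, and $g(s+r)/g(s)\to e^{-mr}$ as $s\to\infty$. Put $Y=1+\int_0^\infty sG(se_i)\,ds$. We first show that
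\begin{equation}\label{eq:mass}
m^{-2}\le C\chi Y .
\end{equation}

Take an approximant that is symmetric about $\Pi=\{z_i=0\}$. Let $\bar x$ be the mirror image of $x$, and let $V=\{z_i>0\}$. Fold a single current, declaring an edge open if it or its mirror image is used. Write $Z^{A}=\la{\sigma_A}\PP^A$. The switching lemma for folded currents \cite{ADTW,DP} gives, for $o,x,y\in V$,
\[
\PP^\es[y\lra\Pi]=G(y,\bar y),\qquad Z^{ox}[x\nlra\Pi]=G(o,x)-G(o,\bar x)\eqqcolon D(x).
\]
Let $S$ be the set of vertices of $V$ not connected to $\Pi$. Conditioning on $S$ shows that
\[
\alpha_{xy}\coloneqq Z^{ox}[x\in S,y\notin S]=\EE^\es\big[\la{\sigma_o\sigma_x}_S;\,o,x\in S,\,y\notin S\big].
\]
Apply the Simon--Lieb inequality (in the form of \cite{DT}) to $S$ on the event $o\in S$, and take expectations. For $z_i\le0$ this gives
\begin{equation}\label{eq:SL}
(1-G(o,\bar o))\,G(o,z)\le\sum_{x\in V,\;y\sim x}\tanh(J_{xy})\,\alpha_{xy}\,G(y,z).
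\end{equation}

Let $\gamma=G(y,\bar y)$ and $\beta=Z^{ox}[x,y\in S,\,x\nlra y]$. Given the folded cluster of $x$, the rest is a sourceless current on a symmetric subgraph. Hence $\alpha_{xy}\le\gamma(\alpha_{xy}+\beta)\le\gamma D(x)$. We use this for space edges, where $\tanh J_{xy}\le\eps$. Now let $xy$ be a time edge. On the event defining $\beta$, this edge and its image are unused, and giving them arbitrary even currents keeps $x,y\in S$. So $\beta\cosh^2J\le D(x)$, and
\[
\alpha_{xy}\le4\eps h\,D(x)\,\gamma/(1-\gamma).
\]
Similarly $\alpha_{xy}\le4\eps hG(o,x)$ for every time edge, which allows us to pass to the limit in \eqref{eq:SL}.

We have $1-G(2se_i)\ge c\min(s,1)$. For $i=0$ this follows from convexity, and for $i\ne0$ from $G(2ke_i)\ge G(2e_i)^k$; in both cases we use that $G\le G_{h_c}$ vanishes at infinity. Take $o_i=n\ge1$, integrate \eqref{eq:SL} over $\{z_i=-k\}$, divide by $g(k)$, and let $k\to\infty$. We get
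\[
e^{-mn}\le C\int_0^\infty\big(g(|n-s|)-g(n+s)\big)w(s)\,ds .
\]
Here $w(s)=G(se_0)/\min(s,1)$ if $i=0$, while $w(s)=G((s-1)e_i)$ on integers $s\ge1$ if $i\ne0$. In both cases $w$ is nonincreasing and $\int sw\le CY$.

Let $n$ be a multiple of $4$. For $s\le n/2$, convexity bounds the difference in the integrand by $C\chi s/n^2$. The remaining $s$ contribute at most $\chi w(n/2)\le C\chi Y/n^2$. So $e^{-mn}\le C\chi Y/n^2$, and choosing $n$ of order $1/m$ proves \eqref{eq:mass}.

Next we bound $Y$. For a time edge $uu'$, \eqref{eq:switch} and Lemma \ref{lem:cur}(e) give
\begin{align*}
\partial G(x,y)/\partial J_{uu'}&=Z^{xu,u'y}[u\nlra u']+Z^{xu',uy}[u\nlra u']\\
&\le4\eps h\big(G(x,u)G(u',y)+G(x,u')G(u,y)\big).
\end{align*}
Since $dJ/dh=-1/(2h)$, it follows that $G_h\le G_{h_1}+4\int_h^{h_1}G_k*G_k\,dk$ for a fixed $h_1>h_c$ close to $h_c$.

As $\widetilde G_i(s,q)\le g(s)$, every $\rho_{i,q}$ is supported in $[m,\infty]$. Therefore $\int|s|\widetilde G_i(s,q)\,ds\le m^{-1}\int\widetilde G_i(s,q)\,ds$, and
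\[
\int|s|\,(G*G)(se_i)\,ds\le\frac Cm\int\min(\chi,|q|^{-2})^2\,d^3q\le\frac{C\chi^{1/2}}m\le C\chi Y^{1/2}.
\]
Since $Y$ is nonincreasing in $h$, we obtain for $h=h_c+\tau$ that
\[
Y(h)\le C+CY(h)^{1/2}\int_h^{h_1}\chi(k)\,dk\le C+CY(h)^{1/2}|\log\tau|^2 .
\]
Thus $Y\le C|\log\tau|^4$, and by \eqref{eq:mass}, $m\ge c\tau^{1/2}|\log\tau|^{-5/2}$ in all four directions.

Finally take $\tau=C'L^{-2}(\log L)^5$, with $C'$ a large constant and $L$ large. The integral of $G_h$ outside the box is at most $4\chi e^{-mL}\le\chi/2$, with $m$ the smallest of the four rates. So its integral inside is at least $c/\tau$, and $G_{h_c}\ge G_h$.
\end{proof}

From now on $h=h_c$. We let the model choose its own ratio of time to space. For $L\ge1$ and $T>0$ put
\[
M(L,T)=\int G(x,t)\,e^{-|x|^2/L^2-t^2/T^2}.
\]
By (F1), $M(L,T)\le CL\min(L,T)$. For $n\ge1$ let $(L_n,T_n)$ maximise $M(L,T)$ subject to $L^3T=16^n$, and let
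\[
M_n=M(L_n,T_n),\qquad\Phi_n=4^{-n}M_n,\qquad\zeta_n=(16^n/M_n)^{1/2}.
\]
The last bound and Lemma \ref{lem:lower} give
\begin{equation}\label{eq:Phi}
cn^{-5}\le\Phi_n\le C\min(L_n/T_n,\,T_n/L_n)^{1/2}.
\end{equation}
So each of $L_n,T_n,\zeta_n$ equals $2^nn^{O(1)}$. The \emph{rescaled spin} at $(x,t)\in\RR^4$ is $\zeta_n\sigma_{([L_nx],T_nt)}$, where $[\,\cdot\,]$ is the nearest lattice point. Let $\Gamma_n(x,t)=\zeta_n^2G([L_nx],T_nt)$.

Call $n$ \emph{regular} if $\Phi_{n'}\le(5/4)^{|n'-n|}\Phi_n$ for all $n'\ge1$. For such $n$,
\begin{equation}\label{eq:reg}
M(aL_n,bT_n)\le4^k(5/4)^{|k|}M_n\quad\text{if }a^3b=16^k,\ k\in\ZZ,\ k>-n,\ aL_n\ge1 .
\end{equation}

\begin{lem}\label{lem:compact}
Every sequence of regular $n\to\infty$ has a subsequence along which $\Gamma_n$ converges in $L^1_{\rm loc}(\RR^4)$ to a function $\Gamma$, and the following hold.
\begin{enumerate}
\item[(i)] $M(aL_n,bT_n)/M_n\to\widetilde M(a,b)\coloneqq\int\Gamma(x,t)e^{-|x|^2/a^2-t^2/b^2}$. In particular $\widetilde M(1,1)=1$.
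\item[(ii)] The Fourier transform of $\Gamma$ is a locally integrable function $u\ge0$. It is nonincreasing in each $|p_i|$, and $u(p)\prod|p_i|$ is polynomially bounded.
\item[(iii)] The correlations of the rescaled spins converge in $L^1_{\rm loc}$ to the Wick sums of $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:reg}, $\int_{|z|\le R}\Gamma_n\le CR^\theta$ for $R\ge1$, where $\theta=\log_25<3$. By (F2), $\Gamma_n(z)\le C_R/\prod|z_i|$ for $|z|\le R$. By Helly's theorem a subsequence converges almost everywhere.

It remains to check that no mass accumulates on the coordinate hyperplanes. By \eqref{eq:reg} with $k<0$, the mass of $\Gamma_n$ in $\{|x|\le R,|t|\le\eta\}$ and in $\{|x|\le\eta,|t|\le R\}$ is uniformly small when $\eta$ is small. For $|x|\ge\eta$, the second part of (F2) gives $\int_{-R}^R\Gamma_n(x,t)\,dt\le C_R\eta^{-3}$. So we have convergence in $L^1_{\rm loc}$, and (i) follows from the growth bound.

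Now $\widehat\Gamma$ is a positive tempered measure, the limit of the rescaled $\widehat G$. By (F3), off the coordinate hyperplanes it has a density $u$ that is nonincreasing in each $|p_i|$, and this gives the stated bound on $u$. Let $K$ be a fixed box. By (F2) and \eqref{eq:reg}, the mass of $\Gamma$ in $K+se_i$ is $O(s^{\theta-3})$ for $i\ne0$ and $O(s^{\theta/4-1})$ for $i=0$. So $(g(\cdot+se_i),\Gamma*g)\to0$ for $g\in C_c^\infty$. By Wiener's lemma, $\widehat\Gamma$ gives no mass to $\{p_i=0\}$. This proves (ii).

For (iii), apply Theorem \ref{thm:gauss} to the normalised volume on the box that corresponds to a fixed cube of $\RR^4$. The integral of the rescaled two-point function over that cube is bounded above and below, and $\delta\le C/\zeta_n\to0$.
\end{proof}

The next lemma says that $\Gamma$ is the Green function of a L\'evy process.

\begin{lem}\label{lem:levy}
For every $\lambda>0$, the function $\lambda u/(1+\lambda u)$ is almost everywhere the Fourier transform of a symmetric positive measure of mass at most $1$.
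\end{lem}

\begin{proof}
For each $n$ choose an approximant whose rescaled correlations of order at most $n$ are within $1/n$ of the true ones on $[-n,n]^4$. Identify points of $\RR^4$ with the nearest vertices. Write $[A]=\zeta_n^{|A|}\la{\sigma_A}$ and $\mathbf Z^{A,B}=\zeta_n^{|A|+|B|}Z^{A,B}$. We pass to a subsequence along which, for almost every tuple of points and each subset $A$ of it, $[A]$ converges to the Wick sum of $\Gamma$. Fix such a tuple.

We first show that different clusters decouple. Let $A_1,B_1,A_2,B_2$ be even subsets such that $S_1=A_1\cup B_1$ and $S_2=A_2\cup B_2$ are disjoint. By \eqref{eq:cond},
\begin{align*}
\Delta(A_1,B_1;A_2,B_2)&\coloneqq[A_1][B_1][A_2][B_2]-\mathbf Z^{A_1\cup A_2,B_1\cup B_2}[S_1\nlra S_2]\\
&=[A_2][B_2]\,\mathbf Z^{A_1,B_1}\big[1-r_{A_2}(\cC(S_1))\,r_{B_2}(\cC(S_1))\big].
\end{align*}
We claim that $\Delta\to0$. The second expression is at most
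\[
[B_2]\,\Delta(A_1,B_1;A_2,\es)+[A_2]\,\Delta(A_1,B_1;B_2,\es),
\]
while the first is symmetric in the indices $1$ and $2$. So it is enough to treat $\Delta(E,\es;E',\es)$, which equals $\mathbf Z^{E,E'}[E\lra E']$ by \eqref{eq:cond}. Put $A=E\cup E'$. By \eqref{eq:switch}, this is at most the $\mathbf Z^{A,\es}$-measure of the event that some cluster contains at least four sources. That is at most
\[
\sum_{a\in A}\mathbf Z^{A,\es}\big[\#(\cC(a)\cap A)-2\big]=\sum_{a\in A}\Big(\sum_{b\in A\setminus a}[ab]\,[A\setminus\{a,b\}]-[A]\Big),
\]
which tends to $0$ by Wick's rule. The claim follows.

Let $F(A,B)=\mathbf Z^{A,B}[A\cup B\text{ lies in one cluster}]$, and fix $x\in A\cup B$. Decompose according to the set $S$ of sources in $\cC(x)$. By \eqref{eq:cond} and the claim,
\[
[A][B]=\sum_{S\ni x}F(A\cap S,B\cap S)\,[A\setminus S]\,[B\setminus S]+o(1).
\]
By induction on $|A\cup B|$, it follows that $F(A,B)$ converges to the connected part of the product of the two Wick sums. This is the sum of $\prod\Gamma$ over the pairings of $A$ and of $B$ whose union is a connected multigraph.

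Given $x,y$ and $W=\{w_1,\dots,w_k\}$, take $A=W\cup\{x,y\}$ and $B=W$ if $k$ is even, and take $A=W\cup\{x\}$ and $B=W\cup\{y\}$ if $k$ is odd. The connected multigraphs are exactly the paths from $x$ to $y$ through all of $W$, each arising once. So \eqref{eq:switch} gives Kac's formula
\begin{equation}\label{eq:kac}
\zeta_n^{2k}\,\mathbf Z^{xy,\es}[W\subset\cC(x)]=F(A,B)\to\sum_{\pi}\Gamma(x-w_{\pi1})\Gamma(w_{\pi1}-w_{\pi2})\dotsm\Gamma(w_{\pi k}-y),
\end{equation}
where $\pi$ runs over the permutations of $\{1,\dots,k\}$.

Next we integrate \eqref{eq:kac}. Fix a cube $Q\subset\RR^4$ and bounded functions $f,f'\ge0$ on $Q$. Let $U_Q$ be the operator on $L^2(Q)$ with kernel $\Gamma(z-z')$; it is bounded and nonnegative definite. Under the finite measure $\mathbf P_n=f(x)f'(y)\,dx\,dy\,\mathbf Z^{xy,\es}$, consider
\[
X=\zeta_n^2\int_Q\mathbf 1\{w\in\cC(x)\}\,dw .
\]
By Lemma \ref{lem:cur}(a) its first moment is bounded, so along a subsequence its law converges to a finite measure $\vartheta$. We claim that the $k$-th moment of $\vartheta$ is $m_k\coloneqq k!\,(f,U_Q^{k+1}f')$.

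Call $(x,y,W)$ $\eta$-separated if any two of its points differ by at least $\eta$ in every coordinate. Write $X^k$ as an integral over $W$, and let $X_{k,\eta}\le X^k$ be the part that comes from $\eta$-separated tuples. We need three estimates.

First, on such tuples $F(A,B)\le C_\eta$, by (F4) and the pointwise bound on $\Gamma_n$. So by \eqref{eq:kac}, $\mathbf P_n[X_{k,\eta}]$ converges, and its limit increases to $m_k$ as $\eta\downarrow0$.

Second, for fixed $K$ we have $\limsup_n\mathbf P_n[X^k-X_{k,\eta};X\le K]\to0$ as $\eta\to0$. Indeed, a failure of separation involves at most two points of $W$, and the other points contribute a power of $K$. By Lemma \ref{lem:cur}(a) and (c), the densities for at most two points are bounded by sums of products of two-point functions along paths. These products converge in $L^1$, so they are uniformly integrable.

Third, $\mathbf P_n[X_{k,\eta}X]\le C_\eta$. Indeed, for a separated tuple and any further point $w$, \eqref{eq:switch}, Lemma \ref{lem:cur}(b) and (F4) give
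\begin{align*}
\zeta_n^{2k+2}\,\mathbf Z^{xy,\es}[W\cup\{w\}\subset\cC(x)]&\le\zeta_n^2\,\mathbf Z^{A,B}[w\lra A\cup B]\\
&\le[B]\sum_{a\in A}[aw]\,[(A\setminus a)\cup w]+[A]\sum_{a\in B}[aw]\,[(B\setminus a)\cup w]\\
&\le C_\eta\sum_{a\ne a'}[aw][wa'],
\end{align*}
and the last sum has bounded integral.

The first two estimates show that the $k$-th moment of $\vartheta$ is at most $m_k$. The first and third show that it is at least $m_k$. This proves the claim. Since $m_k\le k!\,C^{k+1}$, we conclude that
\[
\big(f,U_Q(1+\lambda U_Q)^{-1}f'\big)=\int e^{-\lambda s}\,\vartheta(ds)\ge0,
\]
first for small $\lambda$ and then, by analyticity, for all $\lambda>0$. So $1-(1+\lambda U_Q)^{-1}$ preserves positivity.

Finally let $Q\uparrow\RR^4$, extending $U_Q$ by zero. Let $U$ be the Fourier multiplier $u$, and let $f=\partial_0\partial_1\partial_2\partial_3g$ with $g\in C_c^\infty$. By Lemma \ref{lem:compact}(ii), $Uf\in L^2$, and for large $Q$ we have $U_Qf=\mathbf 1_QUf$. So $(1+\lambda U_Q)^{-1}(1+\lambda U)f\to f$. The functions $(1+\lambda U)f$ are dense in $L^2$, because $(1+\lambda u)\prod p_i$ is polynomially bounded and almost everywhere nonzero. Hence $(1+\lambda U_Q)^{-1}\to(1+\lambda U)^{-1}$ strongly. The multiplier $\lambda u/(1+\lambda u)$ therefore preserves positivity. As it is even and bounded by $1$, it is the transform of a symmetric positive measure of mass at most $1$.
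\end{proof}

\begin{lem}\label{lem:double}
For every limit in Lemma \ref{lem:compact} we have $\widetilde M(\frac12,\frac12)\ge\frac14$. If equality holds, then $\Gamma(z)=\pi^{-2}|z|^{-2}$.
\end{lem}

\begin{proof}
Apply the inequality $1-\cos2s\le4(1-\cos s)$ to the measure of Lemma \ref{lem:levy}. This gives $1+\lambda u(p)\le4(1+\lambda u(2p))$, and letting $\lambda\to\infty$ gives $u(2p)\ge u(p)/4$ almost everywhere. If $\xi$ is a standard Gaussian vector in $\RR^4$, then $\widetilde M(a,a)=\EE\,u(\sqrt2\,\xi/a)$. The inequality follows.

Suppose that equality holds. Then $u(2p)=u(p)/4$ almost everywhere. Since $u$ is monotone and not zero, $\psi=1/u$ is locally bounded. By Lemma \ref{lem:levy}, $\psi$ has a continuous version, and it is the limit of the negative definite functions $\lambda\psi/(\lambda+\psi)$. So it has a L\'evy--Khinchin representation, with killing rate $\psi(0)$ and jump measure $\nu$. Then
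\[
0=4\psi(p)-\psi(2p)=3\psi(0)+2\int(1-\cos p\cdot z)^2\,\nu(dz).
\]
Hence $\psi$ is a quadratic form. By the lattice symmetries,
\[
\psi(p)=a(p_1^2+p_2^2+p_3^2)+bp_0^2 .
\]
Here $a>0$ because $u$ is locally integrable, and $b>0$ because $\Gamma$ is a function.

By the choice of $(L_n,T_n)$, the function $s\mapsto\widetilde M(s,s^{-3})$ is maximal at $s=1$. Up to a constant factor, it is the average of $(\omega\cdot A_s\omega)^{-1}$ over unit vectors $\omega$, where $A_s$ is diagonal with entries $bs^6,as^{-2},as^{-2},as^{-2}$. The average of $(\omega\cdot A_s\omega)^{-2}$ equals $(\det A_s)^{-1/2}$, which does not depend on $s$. By Cauchy--Schwarz, the maximum is attained exactly when $A_s$ is scalar. So $a=b$, and $\Gamma$ is a multiple of $|z|^{-2}$. The multiple is fixed by $\widetilde M(1,1)=1$.
\end{proof}

We can now prove the second result.

\begin{thm}\label{thm:free}
Let $h=h_c$. There are a set $\cN\subset\mathbb N$ of density one and numbers $L_n,T_n,\zeta_n$, each of the form $2^nn^{O(1)}$, with the following property. For every $k$, as $n\to\infty$ in $\cN$,
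\[
\zeta_n^k\Big\langle\prod_{i=1}^k\sigma_{([L_nx_i],\,T_nt_i)}\Big\rangle\longrightarrow\sum_{\text{pairings}}\ \prod_{\{i,l\}}\frac1{\pi^2\big(|x_i-x_l|^2+|t_i-t_l|^2\big)}
\]
in $L^1_{\rm loc}((\RR^4)^k)$. In particular, the integrals of the rescaled spins against bounded, compactly supported test functions converge jointly in law to those of the massless Gaussian free field on $\RR^4$.
\end{thm}

\begin{proof}
We have $\Phi_{n-1}/\Phi_n\ge4M(L_n/2,T_n/2)/M_n$. So Lemmas \ref{lem:compact} and \ref{lem:double} give
\begin{equation}\label{eq:mono}
\Phi_{n-1}\ge(1-o(1))\Phi_n\qquad\text{as $n\to\infty$ through regular values.}
\end{equation}
Define
\[
\Psi_n=\max_{n'\ge1}(4/5)^{|n'-n|}\Phi_{n'},\qquad y_n=\log(\Psi_{n-1}/\Psi_n).
\]
The maximum is attained because $\Phi$ is bounded, and by the triangle inequality any maximiser $n'$ is regular. Also, $n$ is regular exactly when $\Psi_n=\Phi_n$.

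If $n$ is regular, then $y_n\ge-o(1)$ by \eqref{eq:mono}. Suppose that $n$ is large and not regular. A maximiser $n'>n$ would satisfy $\Phi_{n'-1}\le\frac45\Phi_{n'}$, contradicting \eqref{eq:mono}. So $n'<n$, and therefore $y_n\ge\log\frac54$.

Thus $y_n\ge-o(1)$ for all $n$, while $\sum_{n=2}^Ny_n\le C\log N$ by \eqref{eq:Phi}. It follows that $y_n\to0$ along a set $\cN$ of density one. Every large $n\in\cN$ is regular, and satisfies $\Phi_{n-1}\le\Psi_{n-1}=(1+o(1))\Phi_n$. So every subsequential limit along $\cN$ has $\widetilde M(\frac12,\frac12)\le\frac14$. By Lemma \ref{lem:double} that limit is $\pi^{-2}|z|^{-2}$, and Lemma \ref{lem:compact}(iii) gives the convergence of the correlations. Convergence in law follows by the method of moments.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, \emph{Comm. Math. Phys.} 86 (1982).

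\bibitem{AD} M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models, \emph{Ann. of Math.} 194 (2021).

\bibitem{ADTW} M. Aizenman, H. Duminil-Copin, V. Tassion and S. Warzel, Emergent planarity in two-dimensional Ising models with finite-range interactions, \emph{Invent. Math.} 216 (2019).

\bibitem{BK} I. Benjamini and G. Kozma, Arithmetic progressions in the trace of Brownian motion in space, arXiv preprint (2018).

\bibitem{B} J. E. Bj\"ornberg, Infrared bound and mean-field behaviour in the quantum Ising model, \emph{Comm. Math. Phys.} 323 (2013).

\bibitem{BG} J. E. Bj\"ornberg and G. R. Grimmett, The phase transition of the quantum Ising model is sharp, \emph{J. Stat. Phys.} 136 (2009).

\bibitem{CI} N. Crawford and D. Ioffe, Random current representation for transverse field Ising model, \emph{Comm. Math. Phys.} 296 (2010).

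\bibitem{DP} H. Duminil-Copin and R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, arXiv:2404.05700.

\bibitem{DT} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, \emph{Comm. Math. Phys.} 343 (2016).

\bibitem{F} J. Fr\"ohlich, On the triviality of $\lambda\varphi_d^4$ theories and the approach to the critical point in $d\ge4$ dimensions, \emph{Nuclear Phys. B} 200 (1982).

\bibitem{KS} Y. Kamijima and A. Sakai, Mean-field behavior of the quantum Ising susceptibility and a new lace expansion for the classical Ising model, arXiv:2501.06592.

\bibitem{N1} C. M. Newman, Inequalities for Ising models and field theories which obey the Lee--Yang theorem, \emph{Comm. Math. Phys.} 41 (1975).

\bibitem{N2} C. M. Newman, Gaussian correlation inequalities for ferromagnets, \emph{Z. Wahrsch. Verw. Gebiete} 33 (1975).

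\bibitem{P} R. Panis, Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four, arXiv:2309.05797.

\bibitem{S} S. Sachdev, \emph{Quantum Phase Transitions}, Cambridge University Press, 1999.

\end{thebibliography}

\end{document}
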